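\documentclass[a4paper,12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\I}{I}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ev}{ev}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\de}{\partial}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
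\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\allowdisplaybreaks

\title[Finiteness of cohomology]{Finiteness of the cohomology of finite modules\\ for linearly compact Lie superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the cohomology groups of every open subalgebra of a simple linearly compact Lie superalgebra in Kac's list are finite-dimensional. This extends the solution of Gelfand's finiteness conjecture from the Lie algebra of all vector fields to the Hamiltonian, divergence-free and contact Lie algebras and to the super case. We also show that the $q$-th cohomology with coefficients in a tensor product of finite Verma modules, or of their subquotients, lies in degrees bounded independently of the highest weights. Singular vectors, extensions of conformal modules and invariant multilinear operators are special cases.
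\end{abstract}

\section{Introduction}
The finite irreducible modules over the conformal superalgebras of type $W$ and $S$ were determined by Boyallian, Kac, Liberati and Rudakov \cite{bklr}, those over $K_n$ and $CK_6$ by Boyallian, Kac and Liberati \cite{bklK,bklCK}, and those over $K'_4$ by Bagnoli and Caselli \cite{bc}. For the exceptional linearly compact Lie superalgebra $E(3,6)$ the corresponding problem was solved by Kac and Rudakov \cite{kr}, and for $E(5,10)$, $E(4,4)$, $E(3,8)$ by Cantarini, Caselli and Kac \cite{cck510,cck44,cck38}. A central step in these classifications is to show that singular vectors in finite Verma modules have bounded degree. The bound is $3$ for $K'_4$ and $11$ for $E(5,10)$. It is obtained by a computation adapted to each algebra, and the papers \cite{bagnoli,brilli} are devoted to this step alone.

The singular vectors of a module $M$ over a graded Lie superalgebra $\g$ form the group $H^0(\g_{>0},M)$, and it is natural to ask whether the same finiteness holds for all the groups $H^q(\g_{>0},M)$, and for tensor products of modules. Several classical problems are instances of this question. For $q=1$ it governs the extensions of conformal modules, studied by Cheng, Kac and Wakimoto \cite{ckw}. For $q=0$ and a product of $k$ Verma modules it asks for a bound on the order of invariant $k$-linear differential operators \cite{kirillov}; for the Lie algebra $W(m)$ of all vector fields and $k=2$, Grozman \cite{grozman} found the bound $3$. For trivial coefficients it is the finiteness problem raised by Gelfand at the 1970 congress \cite{gelfand}. In the case of $W(1)$ this was settled by Goncharova \cite{goncharova} and by Feigin and Fuchs \cite{ff}. Feigin, Kanel-Belov and Khoroshkin \cite{fkk} proved Gelfand's conjecture for the graded subalgebras of finite codimension in $W(m)$, by showing that tensor products of modules of tensor fields are Noetherian. Related Noetherianity results are due to Iyudu and Sierra \cite{is} and to Sam, Snowden and Tosteson \cite{sst}. Hamiltonian vector fields behave differently. They contain no Euler field, and Gelfand, Kalinin and Fuchs \cite{gkf} found cohomology classes of nonzero degree. To our knowledge it was not known whether each cohomology group of this Lie algebra is finite-dimensional.

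We answer the question for a class of graded Lie superalgebras, called admissible below. It contains the graded Lie superalgebras attached to the ten series and the five exceptions of Kac's classification \cite{kac}, and the annihilation superalgebra of $K'_4$. Let $\g$ be admissible and let $\n$ be a graded subalgebra of finite codimension. We prove that $H^q(\n,M_1\otimes\cdots\otimes M_k)$ is finite-dimensional for all finite modules $M_1,\ldots,M_k$ (Theorem \ref{finite}). If the $M_i$ are subquotients of finite Verma modules, then this group vanishes above a degree which depends only on $\g$, $\n$, $k$ and $q$ (Theorem \ref{uniform}). We have not found this uniformity in the literature even for $W(m)$ with $m>1$ and $q>0$. It follows that every open subalgebra of a Lie superalgebra in Kac's list has finite-dimensional cohomology groups (Theorem \ref{open}), and that a nonzero $\Ext^q$ between irreducible modules forces their conformal weights to differ by a bounded integer (Theorem \ref{ext}). We do not obtain explicit values for the bounds.

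The passage from Noetherianity to finiteness of cohomology is the one used in \cite{fkk}. The new ingredient is a Noetherianity theorem for all four Cartan series, with coefficients in an arbitrary ring $R$ (Theorem \ref{key}). The ring $R$ makes an induction on the number of tensor factors possible, and it also allows us to treat all highest weights at once. To a submodule $N$ we attach the differential operators which send into $N$ every function vanishing to high order on the diagonals. These operators form a finitely generated $\cD$-module, which determines $N$ up to modules with fewer tensor factors. Replacing a module by the differential operators with values in it is the idea behind induced $\cD$-modules \cite{saito}, Lie$^*$ algebras \cite{bd} and pseudoalgebras \cite{bdk}. Our way of separating points is related to the diagonal filtration of Gelfand and Fuchs \cite{fuchs} and to the differentiators of Billig and Futorny \cite{bf}.

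Section 2 contains the preliminaries, and section 3 introduces admissible Lie superalgebras. The main theorems are stated in section 4. In section 5 we define tensor modules and state the Noetherianity theorem, which is proved in sections 6 and 7. The results on cohomology are deduced in section 8, and those on extensions and invariant operators in section 9.

\section{Preliminaries on finite modules}
This section fixes our conventions on modules, cohomology and differential operators. The ground field is $\C$. By a graded Lie superalgebra we mean $\g=\bigoplus_{j\geq -h}\g_j$ with $\dim \g_j<\infty$ for all $j$. We write $\g_{\geq d}=\bigoplus_{j\geq d}\g_j$, and similarly $\g_{<0}$ and $\g_{>0}$.

\begin{defi}
A \emph{graded} $\g$-module is a module $M=\bigoplus_{j\in\Z}M_j$ such that $\g_iM_j\subseteq M_{j-i}$. It is \emph{finite} if it is finitely generated over $U(\g_{<0})$.
\end{defi}

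The sign of the degree is reversed as in \cite{bc}. A finite module has finite-dimensional components, which vanish for $j\ll0$. Since $U(\g_{<0})$ is Noetherian, graded subquotients of finite modules are finite. If $F$ is a finite-dimensional irreducible $\g_0$-module, placed in degree $0$ and annihilated by $\g_{>0}$, then
\[
\Ind(F)=U(\g)\otimes_{U(\g_{\geq0})}F
\]
is a \emph{finite Verma module}. Its quotient by the maximal proper graded submodule is denoted by $\I(F)$. For the annihilation superalgebra of $W_n$, $K_n$, $K'_4$ or $CK_6$, the modules $\I(F)$ are the finite irreducible conformal modules (see \cite[Section 2]{bc}).

The graded dual of $M$ is $M^\vee=\bigoplus_j M_j^*$, with $M_j^*$ in degree $j$. On the dual of a graded module, $\g_i$ raises the degree by $i$. In the same way $\g^\vee$ is a graded $\g$-module.

Let $\n\subseteq\g$ be a graded subalgebra. We denote by $H^q(\n,M)$ the cohomology of the Chevalley--Eilenberg complex $\Lambda^\bullet(\n^\vee)\otimes M$, where exterior powers are taken in the super sense. This is the continuous cohomology of the completion of $\n$; see \cite{fuchs}. The differential preserves the total degree, and we write $H^q(\n,M)_j$ for the component of degree $j$. If $M$ is a tensor product of finite modules, then the graded dual of this complex is the homology complex $\Lambda^\bullet\n\otimes M^\vee$. The algebra $\n$ acts on both complexes, and by Cartan's formula it acts trivially on their homology. The space of singular vectors is $\Sing(M)=H^0(\g_{>0},M)$.

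Associative algebras have a unit, and are not assumed to be commutative or Noetherian. A module is \emph{Noetherian} if ascending chains of submodules stabilize. We use Hilbert's basis theorem in the following form: if $G$ is a Noetherian $R$-module, then $\C[z_1,\ldots,z_n]\otimes G$ is Noetherian over $\C[z_1,\ldots,z_n]\otimes R$.

Let $A$ be a polynomial ring, $\cD(A)$ its ring of differential operators, and $T$ an $A$-module. A \emph{differential operator} $A\to T$ is a map of the form
\[
\phi\longmapsto \sum_\alpha(\de^\alpha\phi)\,v_\alpha ,
\]
where the sum is finite and $v_\alpha\in T$. The coefficients $v_\alpha$ are uniquely determined, and they lie in the $A$-submodule generated by the image of the map. These operators form a right $\cD(A)$-module under composition, namely
\[
\Diff(A,T)=T\otimes_A\cD(A),\qquad (v\otimes D)(\phi)=D(\phi)\,v .
\]

\section{Admissible Lie superalgebras}
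Here we describe the Lie superalgebras to which our results apply. Let $X=\C^m$, let $\cO$ be the ring of polynomials on $X$, and let $\m\subset\cO$ be the ideal of the origin. A \emph{Cartan algebra} is one of the following Lie algebras $\s$ of polynomial vector fields on $X$: all fields $W(m)$, the divergence-free fields $S(m)$ ($m\geq2$), the Hamiltonian fields $H(m)$ ($m$ even), the contact fields $K(m)$ ($m$ odd). It carries the standard grading, possibly multiplied by a positive integer. We set $\fd=\s_{<0}$. Two properties of these algebras will be used throughout.
\begin{description}
\item[C1] $\fd$ is the Lie algebra of a unipotent group acting simply transitively on $X$, and $\s_{\geq0}$ consists of the fields in $\s$ which vanish at $0$.
\item[C2] There is a finite set $\Xi$ of homogeneous differential operators $\xi:\cO\to\Der\cO$, written $f\mapsto\xi_f$, whose images span $\s$.
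\end{description}
For $W(m)$ the operators are $f\mapsto f\de_a$. For $S(m)$ they are $f\mapsto(\de_af)\de_b-(\de_bf)\de_a$. For $H(m)$ and $K(m)$ there is a single operator, which sends $f$ to the field with generating function $f$. By homogeneity, for every $d$ there is $e$ such that $\xi_f\in\s_{\geq d}$ for all $\xi\in\Xi$ and $f\in\m^e$. Conversely, for every $e$ there is $d$ such that $\s_{\geq d}$ lies in the span of the $\xi_f$ with $f\in\m^e$.

The following classical result is needed only to pass from Verma modules to their subquotients.

\begin{thm}[\cite{rudakov1,rudakov2,kostrikin}]\label{rudakov}
Up to isomorphism, a Cartan algebra has only finitely many reducible finite Verma modules.
\end{thm}

\begin{defi}
A graded Lie superalgebra $\g$ is \emph{admissible} if the following hold:
\begin{description}
\item[A1] the even part of $\g$ has a graded subalgebra $\s$, isomorphic to a Cartan algebra, such that $\fd=\s_{<0}$ is the even part of $\g_{<0}$;
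\item[A2] the centralizer of $\g_{<0}$ in $\g$ is finite-dimensional.
\end{description}
\end{defi}

Cartan algebras are admissible. By \emph{Kac's list} we mean the simple linearly compact Lie superalgebras of the classification in \cite{kac}. These are the series $W$, $S$, $H$, $K$, $HO$, $SHO$, $KO$, $SKO$, $SHO^\sim$, $SKO^\sim$, with at least one even variable, and $E(1,6)$, $E(3,6)$, $E(3,8)$, $E(4,4)$, $E(5,10)$.

\begin{prop}\label{list}
Let $L$ be in Kac's list, endowed with its principal filtration. Then $\gr L$ is admissible. The annihilation superalgebra $\mathcal A(K'_4)$ is also admissible.
\end{prop}
\begin{proof}
We use the descriptions given in \cite{chengkac,cantkac}. Apart from the series $SHO^\sim$ and $SKO^\sim$, the algebra $L$ is the completion of $\gr L$. For these two series $\gr L$ is $SHO'(n,n)$ and $SKO'(n,n+1;\frac{n+2}{n})$ respectively. In all cases the centralizer of the negative part lies in the negative part, so \textbf{A2} holds. Denote the even variables by $z_a$ and the odd ones by $\theta_a$. The subalgebra $\s$ in \textbf{A1} is chosen as follows.
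\begin{enumerate}
\item For $W(m,n)$, $H(m,n)$, $K(m,n)$, and for $S(m,n)$ with $m\geq2$, take the vector fields, or generating functions, which involve only the even variables. They form $W(m)$, $H(m)$, $K(m)$, $S(m)$ respectively.
\item For $S(1,n)$ take the fields $f(z)\de_z+\frac1nf'(z)\sum_a\theta_a\de_{\theta_a}$, which form $W(1)$.
\item For $HO(n,n)$ and $KO(n,n+1)$ take the generating functions $\sum_{a=1}^n f_a(z)\theta_a$, which form $W(n)$. For $SHO$, $SHO'$, $SKO$, $SKO'$ take those with $\sum_a\de_af_a=0$, which form $S(n)$.
\item For $E(1,6)$ take the copy of $W(1)$ in the even part. For $E(3,6)$, $E(3,8)$, $E(4,4)$, $E(5,10)$ take the divergence-free vector fields in the even part. They form $S(3)$, $S(3)$, $S(4)$, $S(5)$ respectively. In $E(3,8)$ the bracket of two vector fields has an additional term, but this term vanishes on divergence-free fields.
\end{enumerate}
In each case the even part of the negative part is $\s_{<0}$.

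Finally, by \cite[Section 4]{bc} the algebra $\mathcal A(K'_4)$ is an extension of $K(1,4)_+$ by a central element of degree $0$. The cocycle vanishes on the span of the powers of the even variable, and this span is a copy of $K(1)$. Both conditions follow.
\end{proof}

\begin{lem}\label{restrict}
Let $\g$ be admissible. Then $\g^\vee$ is a finite $\g$-module. Every finite $\g$-module $M$ is finite over $\s$, and the space $(M^\vee)^{\fd}$ of $\fd$-invariants is finite-dimensional.
\end{lem}
\begin{proof}
The space $\g^\vee/\g_{<0}\g^\vee$ is dual to the centralizer of $\g_{<0}$, so it is finite-dimensional. Since the degrees in $\g^\vee$ are bounded below, $\g^\vee$ is finitely generated over $U(\g_{<0})$. By \textbf{A1} and the Poincar\'e--Birkhoff--Witt theorem, $U(\g_{<0})$ is a finitely generated $U(\fd)$-module, so $M$ is finite over $\s$. Lastly, $(M^\vee)^\fd$ is dual to $M/\fd M$.
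\end{proof}

\section{Cohomology of finite modules}
We can now state the main results. Their proofs are completed in sections 8 and 9. In the first two theorems $k=0$ is allowed, and corresponds to trivial coefficients.

\begin{thm}\label{finite}
Let $\g$ be admissible, let $\n\subseteq\g$ be a graded subalgebra of finite codimension, and let $M_1,\ldots,M_k$ be finite $\g$-modules. Then $M_1\otimes\cdots\otimes M_k$ satisfies the descending chain condition on graded $\n$-submodules, and
\[
\dim H^q(\n,M_1\otimes\cdots\otimes M_k)<\infty\quad\text{for all }q\geq0 .
\]
\end{thm}

\begin{thm}\label{uniform}
Let $\g$ and $\n$ be as in Theorem \ref{finite}. For all $k,q\geq0$ there is a constant $c=c(\g,\n,k,q)$ such that
\[
H^q(\n,M_1\otimes\cdots\otimes M_k)_j=0\quad\text{for all }j>c,
\]
whenever each $M_i$ is a graded subquotient of a finite Verma module.
\end{thm}

\begin{thm}\label{open}
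Let $L$ be in Kac's list and let $L'\subseteq L$ be an open subalgebra. Then the continuous cohomology $H^q(L',\C)$ is finite-dimensional for every $q$. In particular this holds for the Lie algebras of formal Hamiltonian, divergence-free and contact vector fields in any number of variables.
\end{thm}

A $\g$-module is \emph{continuous} if each vector is annihilated by $\g_{\geq d}$ for some $d$. We compute $\Ext$ in the category of continuous modules. A \emph{grading element} is an element $t\in\g_0$ such that $[t,a]=ja$ for $a\in\g_j$. It acts on an irreducible $\g_0$-module $F$ by a scalar $\mu_t(F)$, which is the conformal weight up to normalization.

\begin{thm}\label{ext}
Let $\g$ be admissible and let $q\geq0$.
\begin{enumerate}
\item The space $\Ext^q(M,N)$ is finite-dimensional for all finite modules $M$ and $N$.
\item Suppose that $\g$ has a grading element $t$. There is a constant $c'=c'(\g,q)$ such that $\Ext^q(\I(F),\I(F'))=0$ unless $\mu_t(F)-\mu_t(F')$ is an integer of absolute value at most $c'$.
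\end{enumerate}
\end{thm}

\begin{rem}
For $\g=\mathcal A(K'_4)$, the optimal value of $c(\g,\g_{>0},1,0)$ for Verma modules is $3$, by \cite{bc}. The constant must depend on $q$: for $\g=W(1)$, the group $H^q(\g_{>0},\C)$ is nonzero in degree $(3q^2+q)/2$ by \cite{goncharova}. Theorem \ref{uniform} has no analogue for finite-dimensional simple Lie algebras, since already the Verma modules of $\mathfrak{sl}_2$ have singular vectors of arbitrarily large degree.
\end{rem}

\section{Tensor modules}
In sections 5, 6 and 7 we fix a Cartan algebra $\s$. The aim of this section is to introduce a class of modules which contains the duals of tensor products of Verma modules, and which is closed under the operations needed for an induction.

Let $\cO_k=\cO^{\otimes k}$ be the ring of polynomials in $(x_1,\ldots,x_k)\in X^k$, and let $\cD_k=\cD(\cO_k)$. For $f\in\cO$ and $\eta\in\s$, we write $f(x_i)$ and $\eta^{(i)}$ for the corresponding function and vector field on the $i$-th factor. Let $\m_i\subset\cO_k$ be the ideal of the subspace $x_i=0$, and $J_{ij}$ the ideal of the subspace $x_i=x_j$.

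\begin{defi}
Let $R$ be an associative algebra. A \emph{tensor module on $k$ points} over $R$ is an $\cO_k\otimes R$-module $T$, with $k$ commuting $R$-linear representations $\rho_1,\ldots,\rho_k$ of $\s$, such that:
\begin{description}
\item[T1] $\rho_i(\eta)(\phi v)=\eta^{(i)}(\phi)v+\phi\,\rho_i(\eta)v$ for $\eta\in\s$, $\phi\in\cO_k$, $v\in T$;
\item[T2] every vector is annihilated by all sufficiently long products of operators in $\rho_i(\fd)$;
\item[T3] for all $\xi\in\Xi$, $v\in T$ and $i$, there are finitely many $v_\alpha\in T$ such that $\rho_i(\xi_f)v=\sum_\alpha(\de^\alpha f)(x_i)\,v_\alpha$ for all $f\in\cO$;
\item[T4] $T$ is Noetherian over $\cO_k\otimes R$.
\end{description}
The \emph{diagonal action} of $\s$ on $T$ is $\rho=\rho_1+\cdots+\rho_k$.
\end{defi}

A tensor module on $0$ points is simply a Noetherian $R$-module. A subspace of a tensor module which is stable under $\cO_k$, $R$ and all the $\rho_i$ is again a tensor module. For \textbf{T3} this holds because the coefficients of a differential operator lie in the submodule generated by its image.

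\begin{thm}\label{key}
Let $T$ be a tensor module on $k$ points over $R$, and let $d\geq1$. Then $T$, with the diagonal action, is a Noetherian $U(\s_{\geq d})\otimes R$-module.
\end{thm}

The proof occupies the next two sections. We first establish some properties of tensor modules.

\begin{lem}\label{structure}
Let $T$ be a tensor module on $k$ points over $R$, let $r\geq1$ and $i\neq j$.
\begin{enumerate}
\item Let $T^{(i)}$ be the space of $\rho_i(\fd)$-invariants. Multiplication by functions of $x_i$ gives an isomorphism $\cO\otimes T^{(i)}\cong T$. In particular $T^{(i)}\cong T/\m_iT$.
\item $T/\m_i^rT$ is a tensor module on $k-1$ points, with the actions $\rho_l$ for $l\neq i$. Moreover $\rho_i(\s_{\geq d})T\subseteq\m_i^rT$ for $d\gg0$.
\item $T/J_{ij}^rT$ is a tensor module on the $k-1$ points $x_l$, $l\neq j$, with the actions $\rho_i+\rho_j$ and $\rho_l$ for $l\neq i,j$.
\item $T$ is a free $\cO_k$-module.
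\end{enumerate}
\end{lem}
\begin{proof}
(1) By \textbf{T2} the action $\rho_i$ of $\fd$ integrates to an algebraic action of the unipotent group in \textbf{C1}. By \textbf{T1} this makes $T$ an equivariant quasi-coherent sheaf on $X$. The group acts simply transitively on $X$, so the sheaf is the tensor product of $\cO$ with its invariant sections.

(2), (3) Conditions \textbf{T1} and \textbf{T2} are clear, and so is \textbf{T3} except for the action $\rho_i+\rho_j$. For this action we use that, modulo $J_{ij}^r$, the function $(\de^\alpha f)(x_j)$ equals its Taylor polynomial of degree $r-1$ at $x_i$. Let $A$ be $\m_i$ or $J_{ij}$. The modules $A^aT/A^{a+1}T$ are Noetherian over $(\cO_k/A)\otimes R\cong\cO_{k-1}\otimes R$, and \textbf{T4} follows.

For the last claim in (2), choose finitely many generators $v$ of $T$ over $\cO_k\otimes R$. Let $d$ be large and $\eta\in\s_{\geq d}$. By \textbf{C2} and \textbf{T3} we have $\rho_i(\eta)v\in\m_i^rT$ for each generator. We also have $\eta(\cO)\subseteq\m^r$, so \textbf{T1} gives $\rho_i(\eta)T\subseteq\m_i^rT$.

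(4) This follows from (1) and (2) by induction on $k$.
\end{proof}

Let $\cT=\Diff(\cO_k,T)$. By \textbf{T1}, if $P\in\cT$ then $\rho_i(\eta)\circ P\in\cT$. We call a subspace $\cN\subseteq\cT$ \emph{stable} if it is closed under the action of $R$, under composition on the right with $\cD_k$, and under composition on the left with every $\rho_i(\eta)$. We write $\cN(\cO_k)$ for the sum of the images of the operators in $\cN$. If $\cN$ is stable, this subspace of $T$ is preserved by $R$ and by all the $\rho_i$.

\begin{lem}\label{dmod}
Let $T$ be a tensor module on $k$ points over $R$.
\begin{enumerate}
\item Ascending chains of stable subspaces of $\cT$ stabilize.
\item Let $\cN\subseteq\cT$ be stable. There is a subspace $T'\subseteq\cN$ which is a tensor module on $k$ points over $R$, with $\cO_k$ acting by composition on the right, and which has the following properties. The map
\[
\ev:T'\to T,\qquad P\mapsto P(1),
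\]
commutes with $R$ and with the $k$ actions of $\s$. The map $Q\mapsto\ev\circ Q$ sends $\Diff(\cO_k,T')$ onto $\cN$. In particular $\ev(T')=\cN(\cO_k)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\cT_{\leq l}$ be the space of operators of order at most $l$. The associated graded module of $\cT$ is $\C[\zeta_1,\ldots,\zeta_{mk}]\otimes T$, which is Noetherian by \textbf{T4} and Hilbert's theorem. Hence $\cT$ is Noetherian over $\cD_k^{\mathrm{op}}\otimes R$, and (1) follows.

We claim that $\cT_{\leq l}$ is a tensor module, if $\cO_k$ acts by composition on the right and
\[
\rho'_i(\eta)P=\rho_i(\eta)\circ P-P\circ\eta^{(i)} .
\]
In terms of $\cT=T\otimes_{\cO_k}\cD_k$ we have
\begin{equation}\label{adjoint}
\rho'_i(\eta)(v\otimes D)=\rho_i(\eta)v\otimes D+v\otimes[\eta^{(i)},D],
\end{equation}
so $\rho'_i(\eta)$ preserves $\cT_{\leq l}$. Condition \textbf{T1} follows from $[\eta^{(i)},\phi]=\eta^{(i)}(\phi)$. The operators of order at most $l$ in $\cD_k$ form a graded space whose degrees are bounded below, and commutation with $\fd$ lowers the degree. Thus \eqref{adjoint} gives \textbf{T2}.

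For \textbf{T3} put $\eta=\xi_f$ and let $D$ have order at most $l$. By the Leibniz rule and \textbf{T3} for $T$, the right side of \eqref{adjoint} is a finite sum of terms $w\otimes(\de^\alpha f)(x_i)E$, where $w\in T$ and $E\in\cD_k$ do not depend on $f$, and $E$ has order at most $l$. By the Leibniz rule again,
\[
(\de^\alpha f)(x_i)E=\sum_\beta E_\beta\circ(\de^{\alpha+\beta}f)(x_i),
\]
with finitely many $E_\beta$ of order at most $l$ which do not depend on $f$. This proves \textbf{T3}. Each $\cT_{\leq p}/\cT_{\leq p-1}$ is a finite direct sum of copies of $T$, so \textbf{T4} holds, and the claim is proved.

Now choose $l$ such that $T'=\cN\cap\cT_{\leq l}$ generates $\cN$ as a right $\cD_k$-module. Since $\cN$ is stable, $T'$ is a tensor submodule of $\cT_{\leq l}$. The map $\ev$ is equivariant because $\eta^{(i)}(1)=0$. An element $Q$ of $\Diff(\cO_k,T')$ has the form $\phi\mapsto\sum_\alpha P_\alpha\circ(\de^\alpha\phi)$ with $P_\alpha\in T'$. Then $\ev\circ Q=\sum_\alpha P_\alpha\circ\de^\alpha$, and these sums are exactly the elements of $\cN$.
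\end{proof}

We turn to examples. Write $\s^k$ for the direct product of $k$ copies of $\s$. Let $G$ be a Noetherian $R$-module with a commuting action of $(\s_{\geq0})^k$, such that $(\s_{\geq d})^k$ acts by zero for some $d$. Let $\Coind(G)$ be the space of $(\s_{\geq0})^k$-homomorphisms $U(\s^k)\to G$ which vanish on all but finitely many homogeneous components of $U(\fd^k)$. The algebra $\s^k$ acts on it through right multiplication on $U(\s^k)$.

We identify $\Coind(G)$ with $\cO_k\otimes G$ by evaluating homomorphisms on the exponentials $e^z$, $z\in\fd^k$. For $k=1$, the identity $e^z\eta=(e^{\ad z}\eta)e^z$ gives the usual formula for the Lie derivative of a tensor field:
\begin{equation}\label{lie}
(\rho(\eta)\phi)(x)=\eta(\phi)(x)+(\eta_x)_{\geq0}\,\phi(x).
\end{equation}
Here $\eta_x\in\s$ is the pull-back of $\eta$ along the element of $\exp\fd$ which sends $0$ to $x$, and $(\eta_x)_{\geq0}$ is its component in $\s_{\geq0}$. For general $k$ the same formula holds in each factor.

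Modulo $\s_{\geq d}$, the element $\eta_x$ is a linear expression, with polynomial coefficients, in finitely many derivatives of the components of $\eta$ at $x$. Moreover $(\eta_x)_{\geq0}=0$ if $\eta\in\fd$. So \eqref{lie} shows that $\Coind(G)$ is a tensor module on $k$ points over $R$, and that its space of $\fd^k$-invariants is $G$.

\begin{cor}\label{graded}
Let $Y=\bigoplus_{j\geq j_0}Y_j$ be an $\s^k$-module on which $(\s_i)^k$ raises the degree by $i$, with a commuting action of $R$ which preserves the degree. Suppose that each $Y_j$ is Noetherian over $R$, and that the $\fd^k$-invariants of $Y$ lie in finitely many degrees. Then $Y$, with the diagonal action, is Noetherian over $U(\s_{\geq d})\otimes R$ for every $d\geq 1$.
\end{cor}
\begin{proof}[Proof, assuming Theorem \ref{key}]
Choose $b$ such that the invariants lie in degrees at most $b$, and let $G=Y/Y_{>b}$. The projection $Y\to G$ is $(\s_{\geq0})^k$-equivariant, so it induces a morphism $Y\to\Coind(G)$. The kernel is an $\s^k$-submodule contained in $Y_{>b}$. Since $\fd^k$ acts locally nilpotently, a nonzero submodule contains a nonzero invariant. Hence the kernel is zero, and Theorem \ref{key} applies.
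\end{proof}

\section{Tensor modules on one point}
The aim of this section is to treat the case $k=1$ for the whole algebra $\s$, rather than for $\s_{\geq d}$. The ring $R$ is arbitrary, which will be essential in section 7. We write $\cD=\cD_1$.

\begin{lem}\label{invariants}
Let $T$ be a tensor module on one point over $R$, and let $\cN\subseteq\Diff(\cO,T)$ be stable. Then the space of $\fd$-invariants of $T/\cN(\cO)$ is a Noetherian $R$-module.
\end{lem}
\begin{proof}
Set $T_0=T$. Lemma \ref{dmod} gives a tensor module $T_1$ and a map $\delta_1:T_1\to T_0$, commuting with $\s$ and $R$, such that $\delta_1\circ\Diff(\cO,T_1)=\cN$. The operators $Q\in\Diff(\cO,T_1)$ with $\delta_1\circ Q=0$ form a stable subspace, so we may apply the lemma again. Continuing in this way we obtain a complex of tensor modules
\[
\cdots\longrightarrow T_2\xrightarrow{\ \delta_2\ }T_1\xrightarrow{\ \delta_1\ }T_0
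\]
such that $\Diff(\cO,T_\bullet)$ is a resolution of the right $\cD$-module $\Diff(\cO,T)/\cN$. Let $H_j$ be the homology of $T_\bullet$, and let $C_j=T_j/\delta_{j+1}T_{j+1}$. Then $C_0=T/\cN(\cO)$. We make two observations.

First, $H_j=0$ for $j>m$. Indeed, by Lemma \ref{structure} the $\cD$-modules $\Diff(\cO,T_j)$ are free, and evaluation identifies $\Diff(\cO,T_j)\otimes_\cD\cO$ with $T_j$. Hence
\[
H_j=\Tor_j^\cD(\Diff(\cO,T)/\cN,\cO).
\]
The Koszul complex of $\de_1,\ldots,\de_m$ is a free resolution of the $\cD$-module $\cO$ of length $m$, so these groups vanish for $j>m$.

Second, $\s$ acts trivially on $H_j$ for $j\geq1$. Let $\delta_jv=0$ and $\xi\in\Xi$. By \textbf{T3}, the map $Q:f\mapsto\rho(\xi_f)v$ is a differential operator, and $\delta_j\circ Q=0$. By exactness $Q=\delta_{j+1}\circ Q'$ for some $Q'$. Thus $\rho(\xi_f)v$ is a boundary for every $f$, and the claim follows from \textbf{C2}.

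Call a module $C$ over $U(\fd)\otimes R$ \emph{good} if all the groups $H^p(\fd,C)$ are Noetherian over $R$. These groups vanish for $p>m$. If two terms of a short exact sequence are good, then so is the third. A Noetherian $R$-module with trivial action of $\fd$ is good. Each $T_j$ is good, because $T_j\cong\cO\otimes(T_j/\m T_j)$ and $H^\bullet(\fd,\cO)$ is the de Rham cohomology of the affine space $X$.

For $j\geq m$ the first observation gives exact sequences
\[
0\to C_{j+1}\to T_j\to C_j\to0 .
\]
So $H^p(\fd,C_j)$ is Noetherian as soon as $H^{p+1}(\fd,C_{j+1})$ is. By descending induction on $p$, all the $C_j$ with $j\geq m$ are good.

Now let $1\leq j\leq m$, suppose that $C_j$ is good, and consider the exact sequence
\[
0\to H_j\to C_j\to T_{j-1}\to C_{j-1}\to0 .
\]
By the second observation $H_j\subseteq H^0(\fd,C_j)$. Thus $H_j$ is a Noetherian $R$-module with trivial action, so it is good. It follows that $C_{j-1}$ is good. By descending induction on $j$, the module $C_0$ is good.
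\end{proof}

\begin{prop}\label{onepoint}
A tensor module on one point over $R$ is Noetherian over $U(\s)\otimes R$.
\end{prop}
\begin{proof}
Let $N_1\subseteq N_2\subseteq\cdots$ be submodules of $T$. The operators $P\in\Diff(\cO,T)$ with $P(\cO)\subseteq N_j$ form a stable subspace $\cN_j$. By Lemma \ref{dmod} we may assume, after discarding finitely many terms, that all the $\cN_j$ are equal to one subspace $\cN$. Then $\cN(\cO)\subseteq N_j$ for all $j$.

If $v\in N_j$ and $\xi\in\Xi$, then the operator $f\mapsto\rho(\xi_f)v$ belongs to $\cN$. So $\rho(\s)N_j\subseteq\cN(\cO)$. Therefore the quotients $N_j/\cN(\cO)$ form a chain of $R$-submodules in the space of $\fd$-invariants of $T/\cN(\cO)$. This chain stabilizes by Lemma \ref{invariants}.
\end{proof}

\section{Tensor modules on several points}
The aim of this section is to prove Theorem \ref{key} by induction on $k$. The case $k=0$ is condition \textbf{T4}. We fix $k\geq1$ and assume the theorem for $k-1$ points, for all $R$ and all $d$. We also fix $R$ and $d$, and we set $\fa=\s_{\geq d}$. In this section, modules over $U(\fa)\otimes R$ always carry the diagonal action. Let
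\[
I=\prod_{i}\m_i\cdot\prod_{i<j}J_{ij}\ \subset\ \cO_k .
\]
Each factor of $I$ is preserved by the diagonal action of $\fa$. The first two lemmas describe the modules which are controlled by the induction hypothesis.

\begin{lem}\label{boundary}
Let $T$ be a tensor module on $k$ points over $R$. Then $T/I^rT$ is Noetherian over $U(\fa)\otimes R$ for every $r$.
\end{lem}
\begin{proof}
Let $A_1,\ldots,A_p$ be the factors of $I$. By the Artin--Rees lemma, for every ideal $\fb\subseteq\cO_k$ we have $\fb\cap A_l^{r'}\subseteq\fb A_l^r$ for $r'\gg0$. Applying this to $\fb=A_1^r\cdots A_{l-1}^r$ for $l=2,\ldots,p$, we find $r'$ such that $\bigcap_lA_l^{r'}\subseteq I^r$. Since $T$ is free over $\cO_k$, we get $\bigcap_lA_l^{r'}T\subseteq I^rT$. Thus $T/I^rT$ is a subquotient of $\bigoplus_lT/A_l^{r'}T$, and it suffices to treat each summand.

By Lemma \ref{structure}, $T/J_{ij}^{r'}T$ is a tensor module on $k-1$ points with the same diagonal action, so it is Noetherian by induction. The module $T/\m_i^{r'}T$ is also a tensor module on $k-1$ points. For large $d'\geq d$, the operators $\rho_i(\s_{\geq d'})$ act on it by zero, so its two diagonal actions agree on $\s_{\geq d'}$. By induction it is Noetherian over $U(\s_{\geq d'})\otimes R$, and hence over $U(\fa)\otimes R$.
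\end{proof}

\begin{lem}\label{plus}
Let $T$ be a tensor module on $k$ points over $R$, and let $Y\subseteq T$ be a subspace preserved by $R$ and by all the $\rho_i$. Set
\[
Y^+=\{v\in T:\ \rho_1(\eta_1)\cdots\rho_k(\eta_k)v\in Y\text{ for all }\eta_1,\ldots,\eta_k\in\s\}.
\]
Then $Y^+/Y$ is Noetherian over $U(\fa)\otimes R$.
\end{lem}
\begin{proof}
Let $Y_i$ be the set of $v$ such that $\rho_1(\eta_1)\cdots\rho_i(\eta_i)v\in Y$ for all $\eta_1,\ldots,\eta_i\in\s$. Then
\[
Y=Y_0\subseteq Y_1\subseteq\cdots\subseteq Y_k=Y^+ .
\]
Each $Y_i$ is preserved by $R$ and by all the $\rho_j$, and $\rho_i(\s)$ acts by zero on $Y_i/Y_{i-1}$.

Fix $i$ and put $R'=U(\fa)\otimes R$, where now $\fa$ acts on $T$ by $\sum_{j\neq i}\rho_j$. This action commutes with $\rho_i$ and with the functions of $x_i$. By Lemma \ref{structure} and the induction hypothesis, $T/\m_iT$ is Noetherian over $R'$. Since $T\cong\cO\otimes(T/\m_iT)$, Hilbert's theorem shows that $T$ is Noetherian over $\cO\otimes R'$. So $T$, with the action $\rho_i$, is a tensor module on the single point $x_i$ over $R'$.

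By Proposition \ref{onepoint}, $T$ is Noetherian over $U(\s)\otimes R'$. On the subquotient $Y_i/Y_{i-1}$ the factor $\s$ acts by zero, so this subquotient is Noetherian over $R'$. For the same reason, the action of $R'$ on it is the diagonal action of $U(\fa)\otimes R$.
\end{proof}

From now on we fix a tensor module $T$ on $k$ points over $R$. The diagonal action does not distinguish the points, so we symmetrize $T$. For a permutation $\sigma$ of $\{1,\ldots,k\}$, let $T^\sigma$ be the space $T$ with the points relabelled: the $i$-th point and the $i$-th action of $T^\sigma$ are $x_{\sigma(i)}$ and $\rho_{\sigma(i)}$. Then $\widetilde T=\bigoplus_\sigma T^\sigma$ is a tensor module on $k$ points, and we denote its actions by $\tilde\rho_i$. Let
\[
\iota:T\to\widetilde T,\qquad \pi:\widetilde T\to T
\]
be the diagonal embedding and the sum of the components. Both maps commute with $R$ and with the diagonal action, and $\pi\iota$ is multiplication by $k!$.

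To a $U(\fa)\otimes R$-submodule $N\subseteq T$ we attach the space
\[
\cN(N)=\{P\in\Diff(\cO_k,\widetilde T):\ \pi P(I^r)\subseteq N\text{ for some }r\}.
\]
We fix $e$ such that $\xi_f\in\fa$ for all $\xi\in\Xi$ and $f\in\m^e$.

\begin{lem}\label{stable}
The space $\cN(N)$ is stable.
\end{lem}
\begin{proof}
It is clearly an $R$-submodule. It is a right $\cD_k$-submodule because an operator of order $l$ maps $I^{r+l}$ into $I^r$. Let $P$ and $r$ satisfy $\pi P(I^r)\subseteq N$, and fix $\xi\in\Xi$ and an index $i$. By \textbf{C2} it remains to show that $\tilde\rho_i(\xi_f)\circ P\in\cN(N)$ for all $f\in\cO$.

Consider $\cO\otimes\cO_k$ as the ring of polynomials in $(x_0,x_1,\ldots,x_k)$, and define $\m_0$ and $J_{0j}$ as before. For $j=1,\ldots,k$ define a linear map
\[
B_j:\cO\otimes\cO_k\to\widetilde T,\qquad B_j(f\otimes\phi)=\tilde\rho_j(\xi_f)P(\phi).
\]
By \textbf{T1} and \textbf{T3}, it has the form $B_j(\Psi)=\sum_\beta(\de^\beta\Psi)|_{x_0=x_j}\,w_\beta$ for finitely many $w_\beta\in\widetilde T$. So there is $s$ such that
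\begin{equation}\label{support}
B_j(J_{0j}^s)=0\quad\text{for all }j.
\end{equation}
If $f\in\m^e$ and $\phi\in I^r$, then $\pi\sum_jB_j(f\otimes\phi)=\rho(\xi_f)\pi P(\phi)$ lies in $N$. Therefore
\begin{equation}\label{sum}
\pi\sum_jB_j(\Psi)\in N\quad\text{for all }\Psi\in\m^e\otimes I^r .
\end{equation}

Let $\fb=\m_0^e\prod_{j\neq i}J_{0j}^s$, where $j$ ranges over $\{1,\ldots,k\}\setminus\{i\}$. At a common zero of $\fb$ and $J_{0i}$ we have $x_i=0$ or $x_i=x_j$ for some $j\neq i$, so $I$ vanishes there. By the Nullstellensatz, $I^u\subseteq\fb+J_{0i}^s$ for some $u$. Given $f\in\cO$ and $\phi\in I^{r+u}$, we may thus write
\[
f\otimes\phi=\Psi+\Psi',\qquad\Psi\in\fb I^r,\quad\Psi'\in J_{0i}^s .
\]
By \eqref{support} we have $B_i(\Psi')=0$, and $B_j(\Psi)=0$ for $j\neq i$. Hence
\[
\pi\,\tilde\rho_i(\xi_f)P(\phi)=\pi B_i(\Psi)=\pi\sum_jB_j(\Psi).
\]
This lies in $N$ by \eqref{sum}, since $\fb I^r\subseteq\m^e\otimes I^r$.
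\end{proof}

\begin{lem}\label{separate}
Let $Y=\cN(N)(\cO_k)\subseteq\widetilde T$. Then $\iota(N)\subseteq Y^+$.
\end{lem}
\begin{proof}
Fix $v\in N$ and $\xi^1,\ldots,\xi^k\in\Xi$. For every map $\sigma:\{1,\ldots,k\}\to\{1,\ldots,k\}$, not necessarily bijective, define $P_\sigma:\cO_k\to T$ by
\[
P_\sigma(f_1\otimes\cdots\otimes f_k)=\rho_{\sigma(1)}(\xi^1_{f_1})\cdots\rho_{\sigma(k)}(\xi^k_{f_k})\,v .
\]
Applying \textbf{T1} and \textbf{T3} to one factor at a time, from right to left, we obtain
\begin{equation}\label{poly}
P_\sigma(\phi)=\sum_\beta(\de^\beta\phi)(x_{\sigma(1)},\ldots,x_{\sigma(k)})\,v_\beta
\end{equation}
for finitely many $v_\beta\in T$.

If $\sigma$ is a permutation, \eqref{poly} says that $P_\sigma$ is a differential operator $\cO_k\to T^\sigma$. These operators are the components of an element $P\in\Diff(\cO_k,\widetilde T)$, and
\[
P(f_1\otimes\cdots\otimes f_k)=\tilde\rho_1(\xi^1_{f_1})\cdots\tilde\rho_k(\xi^k_{f_k})\,\iota(v).
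\]
If $\sigma(a)=\sigma(b)$ for some $a\neq b$, then \eqref{poly} shows that $P_\sigma$ vanishes on a power of $J_{ab}$. So for large $r$, the map $\pi P$ agrees on $I^r$ with the sum of the $P_\sigma$ over all maps $\sigma$. This sum is
\[
f_1\otimes\cdots\otimes f_k\longmapsto\rho(\xi^1_{f_1})\cdots\rho(\xi^k_{f_k})\,v,
\]
which sends $(\m^e)^{\otimes k}$ into $N$. For $r\geq e$ we have $I^r\subseteq(\m^e)^{\otimes k}$. Hence $P\in\cN(N)$, and all the values of $P$ lie in $Y$. By \textbf{C2} this gives $\iota(v)\in Y^+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Let $N_1\subseteq N_2\subseteq\cdots$ be $U(\fa)\otimes R$-submodules of $T$. The spaces $\cN(N_j)$ form an ascending chain of stable subspaces, by Lemma \ref{stable}. By Lemma \ref{dmod} we may assume, after discarding finitely many terms, that they are all equal to one subspace $\cN$. Let $Y=\cN(\cO_k)$ and $K=\iota^{-1}(Y)$. It suffices to show that both the chain $(N_j+K)/K$ and the chain $N_j\cap K$ stabilize.

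By Lemma \ref{separate}, the map $\iota$ embeds the first chain in $Y^+/Y$. This module is Noetherian by Lemma \ref{plus}, applied to $\widetilde T$.

For the second chain, take $T'\subseteq\cN$ as in Lemma \ref{dmod}. Let $P_1,\ldots,P_p$ generate $T'$ over $\cO_k\otimes R$. Since they belong to $\cN=\cN(N_1)$, there is $r$ such that $\pi P_a(I^r)\subseteq N_1$ for all $a$. A function $\phi$ acts on $T'$ by $P\mapsto P\circ\phi$, and $\ev(P\circ\phi)=P(\phi)$. Hence $\pi\ev(I^rT')\subseteq N_1$.

We also have $\ev(T')=Y$. Therefore $\pi(Y)/(N_1\cap\pi(Y))$ is a quotient of $T'/I^rT'$, which is Noetherian by Lemma \ref{boundary}. So the chain $N_j\cap\pi(Y)$ stabilizes. Finally $K\subseteq\pi(Y)$, because $\pi\iota$ is multiplication by $k!$. Thus the chain $N_j\cap K$ stabilizes as well.
\end{proof}

\section{The degree of cohomology classes}
In this section we deduce Theorems \ref{finite}, \ref{open} and \ref{uniform} from Corollary \ref{graded}. Let $\g$ be admissible, with subalgebra $\s$, and let $\n$ be a graded subalgebra of finite codimension. We choose $d\geq1$ such that $\fa=\s_{\geq d}$ is contained in $\n$. Since $\s$ is even, it acts on tensor products without signs.

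\begin{proof}[Proof of Theorem \ref{finite}]
Let $M=M_1\otimes\cdots\otimes M_k$. Its graded dual $M_1^\vee\otimes\cdots\otimes M_k^\vee$ is an $\s^k$-module with finite-dimensional components. Its space of $\fd^k$-invariants is $\bigotimes_i(M_i^\vee)^\fd$, which is finite-dimensional by Lemma \ref{restrict}. By Corollary \ref{graded} with $R=\C$, the module $M^\vee$ is Noetherian over $U(\fa)$. Taking annihilators, we see that $M$ satisfies the descending chain condition on graded $\fa$-submodules, and hence on graded $\n$-submodules.

By Lemma \ref{restrict}, the same applies to $(\g^\vee)^{\otimes q}\otimes M$. The group $H^q(\n,M)$ is a graded $\fa$-subquotient of this module, and $\fa$ acts on it trivially. A graded trivial module which satisfies the descending chain condition is finite-dimensional.
\end{proof}

\begin{proof}[Proof of Theorem \ref{open}]
By Proposition \ref{list}, $\gr L$ is admissible. Since $L'$ is open, $\gr L'$ is a graded subalgebra of finite codimension in $\gr L$. The filtration of $L'$ induces an increasing filtration on its complex of continuous cochains. This filtration is exhaustive, and it is bounded below on the $q$-cochains for each $q$. The associated graded complex is $\Lambda^\bullet((\gr L')^\vee)$. Hence
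\[
\dim H^q(L',\C)\leq\dim H^q(\gr L',\C),
\]
and the right side is finite by Theorem \ref{finite}.
\end{proof}

For the uniform bound we first consider the Verma modules of $\s$, which we denote by $\Ind_\s(F)$.

\begin{prop}\label{universal}
Let $B$ be a graded $\fa$-subquotient of a tensor product of finitely many finite $\s$-modules, and let $k,q\geq0$. There is a constant $c$ such that
\[
H^q\big(\fa,\,B\otimes\Ind_\s(F_1)\otimes\cdots\otimes\Ind_\s(F_k)\big)_j=0
\]
for all $j>c$ and all finite-dimensional irreducible $\s_0$-modules $F_1,\ldots,F_k$.
\end{prop}
\begin{proof}
Let $U=U((\s_0)^k)$, a Noetherian algebra, and let $R=U^{\mathrm{op}}$. We regard $U$ as an $(\s_{\geq0})^k$-module by left multiplication, with $(\s_{>0})^k$ acting by zero, and as an $R$-module by right multiplication. Let
\[
\mathbb T=\Coind(U)=\cO_k\otimes U,
\]
graded by the degree in $\cO_k$. With $G=F_1^*\otimes\cdots\otimes F_k^*$ we have
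\[
\big(\Ind_\s(F_1)\otimes\cdots\otimes\Ind_\s(F_k)\big)^\vee=\Coind(G)=\mathbb T\otimes_UG .
\]
Consider the homology complex $E_p=\Lambda^p\fa\otimes B^\vee\otimes\mathbb T$, which does not depend on the $F_i$. Its components $E_{p,j}$ of degree $j$ are finitely generated free right $U$-modules. The group in the statement is dual to the $q$-th homology of $E_{\bullet,j}\otimes_UG$.

Suppose that $B$ is a subquotient of $N_1\otimes\cdots\otimes N_l$, with $N_i$ finite. Then $E_p$ is a $U(\fa)\otimes R$-subquotient of
\[
Y=\s^{\otimes p}\otimes N_1^\vee\otimes\cdots\otimes N_l^\vee\otimes\mathbb T .
\]
This is an $\s^{p+l+k}$-module whose components are finitely generated over $R$. By Lemma \ref{restrict}, its $\fd^{p+l+k}$-invariants lie in finitely many degrees. So Corollary \ref{graded} shows that $E_p$ is Noetherian over $U(\fa)\otimes R$. Since $\fa$ acts trivially on $H_p(E_\bullet)$, this homology is finitely generated over $R$. As $R$ preserves the degree, $H_p(E_\bullet)$ lies in finitely many degrees.

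Choose $c$ such that $H_p(E_{\bullet,j})=0$ for all $p\leq q$ and $j>c$. For such $j$ the sequence
\[
E_{q+1,j}\to E_{q,j}\to\cdots\to E_{0,j}\to0
\]
is an exact sequence of projective modules. It therefore splits, and it remains exact after tensoring with $G$.
\end{proof}

For a graded module $M$ we write $M[a]$ for the shifted module with $M[a]_j=M_{j-a}$.

\begin{lem}\label{factors}
There are a number $b$ and a finite set $\mathcal L$ of finite $\s$-modules with the following property. Every graded subquotient of a finite Verma module for $\g$ has a finite filtration by graded $\s$-submodules, with factors of the form $N[a]$. Here $0\leq a\leq b$, and $N$ is either a finite Verma module for $\s$ or an element of $\mathcal L$.
\end{lem}
\begin{proof}
Finite $\s$-modules have finite length in the graded category. Indeed, they are Noetherian over $U(\fd)$, and they satisfy the descending chain condition by Theorem \ref{finite}. Let $\mathcal L$ be the set of graded composition factors of the reducible finite Verma modules for $\s$. It is finite by Theorem \ref{rudakov}.

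Choose $b$ such that $U(\g_{<0})$ is generated as a left $U(\fd)$-module by its components of degrees $0,-1,\ldots,-b$. For a finite Verma module $\Ind(F)$ over $\g$, let $G=\bigoplus_{j\leq b}\Ind(F)_j$. This is a finite-dimensional $\s_{\geq0}$-submodule, and $\Ind(F)$ is a quotient of $U(\s)\otimes_{U(\s_{\geq0})}G$. The module $G$ has a graded filtration whose factors are irreducible $\s_0$-modules, each lying in a single degree $a\in[0,b]$. So $U(\s)\otimes_{U(\s_{\geq0})}G$ has a filtration with factors $\Ind_\s(F')[a]$. Each $\Ind_\s(F')$ is irreducible or has its composition factors in $\mathcal L$. The claim follows from the Jordan--H\"older theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniform}]
Let $M=M_1\otimes\cdots\otimes M_k$. The Hochschild--Serre spectral sequence of the subalgebra $\fa\subseteq\n$ (see \cite[Chapter 1]{fuchs}) preserves the degree. It converges to $H^\bullet(\n,M)$ and has first page
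\[
E_1^{p,p'}=H^{p'}(\fa,B_p\otimes M),\qquad B_p=\Lambda^p\big((\n/\fa)^\vee\big).
\]
So it suffices to bound the degrees of the finitely many groups with $p+p'=q$. The module $B_p$ is a graded $\fa$-subquotient of $(\g^\vee)^{\otimes p}$, and $\g^\vee$ is finite over $\s$.

By Lemma \ref{factors}, $M$ has a finite filtration by graded $\s$-submodules with factors $(N_1\otimes\cdots\otimes N_k)[a]$. Here $0\leq a\leq kb$, and each $N_i$ is a finite Verma module for $\s$ or belongs to $\mathcal L$. By the long exact sequence in cohomology, it suffices to bound the degrees of
\[
H^{p'}(\fa,B_p\otimes N_1\otimes\cdots\otimes N_k).
\]
Let $B$ be the tensor product of $B_p$ with those $N_i$ which belong to $\mathcal L$. There are only finitely many possibilities for $B$, and the remaining $N_i$ are Verma modules. Proposition \ref{universal} gives a bound for each possibility.
\end{proof}

\section{Extensions and invariant operators}
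This last section contains the proof of Theorem \ref{ext} and two further consequences. Throughout, $\g$ is admissible.

\begin{proof}[Proof of Theorem \ref{ext}]
Let $N$ be a continuous $\g_{\geq0}$-module. Its continuous cohomology is
\[
H^q(\g_{>0},N)=\varinjlim_dH^q(\g_{>0}/\g_{\geq d},N^{\g_{\geq d}}).
\]
If $N$ is injective among continuous modules, then $N^{\g_{\geq d}}$ is injective over $\g_{\geq0}/\g_{\geq d}$, and so over $\g_{>0}/\g_{\geq d}$. Hence these groups are the derived functors of $N\mapsto N^{\g_{>0}}$. Induction from $\g_{\geq0}$ to $\g$ is exact and left adjoint to restriction. For a continuous $\g$-module $N$ we thus have a spectral sequence
\begin{equation}\label{ss}
\Ext^p_{\g_0}\big(F,H^{p'}(\g_{>0},N)\big)\ \Longrightarrow\ \Ext^{p+p'}(\Ind(F),N).
\end{equation}

(1) By \eqref{ss} and Theorem \ref{finite}, the space $\Ext^q(\Ind(F),N)$ is finite-dimensional when $N$ is finite. A finite module $M$ is generated by a finite-dimensional graded $\g_{\geq0}$-submodule $G$. So there is an exact sequence
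\[
0\to K\to U(\g)\otimes_{U(\g_{\geq0})}G\to M\to0,
\]
in which $K$ is finite and the middle term has a finite filtration by shifted finite Verma modules. The claim follows from the long exact sequence, by induction on $q$.

(2) The element $t$ is central in $\g_0$, and it acts on $H^{p'}(\g_{>0},\I(F'))_j$ by the scalar $\mu_t(F')-j$. So \eqref{ss} and Theorem \ref{uniform} give a constant $c_q$ such that $\Ext^q(\Ind(F),\I(F'))=0$ unless $\mu_t(F')-\mu_t(F)\in\{0,1,\ldots,c_q\}$.

Let $K$ be the kernel of $\Ind(F)\to\I(F)$. By Lemma \ref{factors} it has finite length, and there is a constant $b'$ such that every nonzero graded subquotient of a finite Verma module has a nonzero component of degree at most $b'$. Hence the composition factors of $K$ are modules $\I(F'')$ with $\mu_t(F)-\mu_t(F'')\in\{1,\ldots,b'\}$. The exact sequence
\[
\Ext^{q-1}(K,\I(F'))\to\Ext^q(\I(F),\I(F'))\to\Ext^q(\Ind(F),\I(F'))
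\]
shows, by induction on $q$, that we may take $c'(\g,0)=c_0$ and
\[
c'(\g,q)=\max\{c_q,\ c'(\g,q-1)+b'\}. \qedhere
\]
\end{proof}

Let $T(F)=\Ind(F^*)^\vee$ be the $\g$-module of polynomial tensor fields of type $F$. A $\g$-homomorphism
\[
\Phi:T(F_1)\otimes\cdots\otimes T(F_k)\to T(F)
\]
is determined by its value at the origin, that is, by its composition with the projection $T(F)\to T(F)_0=F$. We say that $\Phi$ has \emph{order at most $c$} if this composition vanishes in all degrees greater than $c$. This means that $\Phi$ is a multilinear differential operator of total weighted order at most $c$.

\begin{cor}
For every $k$ there is a constant $c$, depending only on $\g$ and $k$, such that every $\g$-invariant $k$-linear operator between modules of tensor fields has order at most $c$.
\end{cor}
\begin{proof}
The value at the origin factors through the $\g_{>0}$-coinvariants of $T(F_1)\otimes\cdots\otimes T(F_k)$. These form the graded dual of $\Sing(\Ind(F_1^*)\otimes\cdots\otimes\Ind(F_k^*))$. Apply Theorem \ref{uniform} with $\n=\g_{>0}$ and $q=0$.
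\end{proof}

\begin{cor}
Every graded subalgebra $\n$ of finite codimension in $\g_{>0}$ is finitely presented.
\end{cor}
\begin{proof}
For a positively graded Lie superalgebra, minimal sets of homogeneous generators and relations correspond to bases of $H_1(\n,\C)$ and $H_2(\n,\C)$. Both spaces are finite-dimensional by Theorem \ref{finite}.
\end{proof}

\end{document}
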